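# From Multipole Quasi-modes to Isopolar Invariants and Resonant Rigidity of Obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the inverse resonance problem for the Dirichlet Laplacian outside a smooth compact obstacle in $\mathbb R^d$, $d$ even. We prove that the resonances determine the eigenvalues of the scattering matrix at every frequency. As an application, every ellipse, and every solid ellipsoid of even dimension, is determined by its resonances among all smooth obstacles. No convexity, connectedness, symmetry, analyticity or closeness is required of the competitor. We also prove that connected planar obstacles with an axis of symmetry admit no nontrivial isopolar deformation within that class. The proofs use families of quasi-modes of a boundary operator, which produce strings of resonances tending to zero on remote sheets of the logarithmic cover.

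## 1 Introduction

The resonances of an obstacle play for the exterior Dirichlet problem the role that the eigenvalues play for the interior one. Obstacles with the same resonances are called *isopolar*. This article deals with the exterior form of Kac's question: must isopolar obstacles be congruent?

Few positive results are known (see the survey [DH]). Hassell and Zworski [HZw] proved that the ball in $\mathbb R^3$ is determined by its resonances, and Christiansen [C2] treated balls with Neumann conditions in odd dimensions. Zelditch [Z] recovered a mirror symmetric pair of analytic planar obstacles, within that class, from the wave invariants of the ray trapped between them. Hassell and Zelditch [HaZe] proved compactness of sets of planar obstacles with a given scattering phase. For Schrödinger operators in even dimensions, Christiansen [C3] showed that the resonances determine the heat coefficients.

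For the interior problem, Hezari and Zelditch [HeZe] proved that ellipses of small eccentricity are spectrally determined, and Koval [Ko] obtained local uniqueness for almost every ellipse. These proofs use periodic billiard trajectories. The exterior of an ellipse has none, and its wave trace is smooth for $t\ne0$.

We consider the following problems in even dimensions.

**Problem I.** *Do the resonances determine the scattering phase?*

Theorem 1 shows that they do, and that they even determine the individual phase shifts. For connected planar obstacles they therefore determine the interior Dirichlet spectrum.

**Problem II.** *Are ellipses and ellipsoids determined by their resonances among all obstacles?*

Theorem 2 gives an affirmative answer for all values of the semi-axes. To our knowledge, no connected obstacle other than a ball was known to have this property.

**Problem III.** *Are isopolar deformations trivial?*

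Theorem 3 proves this for connected planar obstacles with an axis of symmetry. The interior result of De Simoi, Kaloshin and Wei [DKW] for this class requires the domain to be close to a disc.

The strategy resembles that of Popov and Topalov [PT], who obtain isospectral invariants without a trace formula. They reduce the problem to the boundary and construct quasi-eigenvalues depending smoothly on a parameter. Polynomial separation of the spectrum then traps each family. We work instead at low frequencies, where KAM theory is not needed.

| Billiard tables [PT] | Obstacles |
|---|---|
| eigenvalues tending to $\infty$ | resonances tending to $0$ |
| monodromy operator | boundary operator $K(\lambda^2)$ |
| quasi-modes on Kronecker tori | multipoles of order $n$ |
| polynomially separated intervals | clusters of size $\lambda^{d-2+2n}$ |
| Mather's $\beta$-function | multipole forms and phase shifts |

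*Sketch of the proof.* The resonances are the solutions of
$$(\log\lambda-i\pi/2)\,\kappa(\lambda^2)=1,$$
where $\kappa$ runs over the eigenvalues of a compact operator $K$. Near zero these eigenvalues form analytic families, arranged in separated clusters. A family that vanishes at zero generates infinitely many resonances tending to zero. If a second obstacle has the same resonances, separation leaves only finitely many of its families able to account for them, and analyticity forces one of these to coincide with the given family. Hence the Fredholm determinants of the two operators agree. The ellipsoid is then recognized from its volume and its dipole cluster.

Section 2 contains the statements, and Section 3 the reduction to the boundary. The families are constructed in Section 4 and matched in Section 5. Theorems 2 and 3 are proved in Sections 6 and 7.

## 2 Main Results

### 2.1 Resonances and multipole forms

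Let $d\ge2$ be even and set $\nu=d/2-1$. An *obstacle* $\mathcal O\subset\mathbb R^d$ is the closure of a nonempty bounded open set with $C^\infty$ boundary $\Gamma$, such that $\mathbb R^d\setminus\mathcal O$ is connected. Its volume is $|\mathcal O|$.

The exterior Dirichlet resolvent $R(\lambda)=(-\Delta-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically from $0<\arg\lambda<\pi$ to the Riemann surface $\Lambda$ of $\log\lambda$. Its poles on $\Lambda$ are the *resonances*. The multiplicity of a resonance is the rank of the residue of $2\lambda R(\lambda)$. Isopolar obstacles have the same resonances with the same multiplicities.

The scattering matrix $S(\lambda)$, $\lambda>0$, is unitary on $L^2(\mathbb S^{d-1})$. The operator $S(\lambda)-I$ is of trace class and real analytic in $\lambda$.

Let $\mathcal H_n$ be the space of homogeneous harmonic polynomials of degree $n$, with the norm of $L^2(\mathbb S^{d-1})$. For a harmonic polynomial $f$ set $\mathcal E(f)=\int_{\mathbb R^d}|\nabla u|^2dx$. Here $u$ is continuous, harmonic off $\Gamma$ and equal to $f$ on $\Gamma$; it tends to zero at infinity if $d\ge4$ and is bounded if $d=2$. The *multipole form* of order $n\ge1$ is the quadratic form on $\mathcal H_n$ given by
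$$M_n(Y)=\min\{\mathcal E(Y+p):\ p\text{ a harmonic polynomial of degree}<n\}.$$
Its eigenvalues are invariant under rigid motions of $\mathcal O$. A prime will mark objects attached to a second obstacle $\mathcal O'$.

### 2.2 Statements

**Theorem 1.** *Let $\mathcal O$ and $\mathcal O'$ be isopolar obstacles in $\mathbb R^d$, $d$ even. Then the following holds.*

1. *For each $n\ge1$ the forms $M_n$ and $M_n'$ have the same eigenvalues.*
2. *For each $\lambda>0$ the operators $S(\lambda)$ and $S'(\lambda)$ have the same eigenvalues different from $1$, with the same multiplicities.*
3. *We have $|\mathcal O|=|\mathcal O'|$. If $d=2$ and both obstacles are connected, their interiors have the same Dirichlet spectrum.*

**Theorem 2.** *Let $E\subset\mathbb R^d$, $d$ even, be a solid ellipsoid. Every obstacle isopolar to $E$ is congruent to $E$.*

**Theorem 3.** *Let $\mathcal O_s\subset\mathbb R^2$, $s\in[0,1]$, be connected obstacles, symmetric with respect to the horizontal axis, whose boundaries are given by a continuous family of embeddings of the circle. If they are isopolar, then they are translates of each other.*

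**Remark 2.1.** Theorem 3, and Theorems 1 and 2 for $d\ge4$, use only the resonances with $|\lambda|<\varepsilon$, for an arbitrary $\varepsilon>0$. The method depends on the logarithmic branching and gives nothing in odd dimensions. We do not know whether the symmetry can be removed from Theorem 3.

## 3 Reduction to the boundary

On $\Lambda$ we use the functions
$$\zeta=\lambda^2,\qquad z=\log\lambda-\frac{i\pi}2,\qquad\text{so that}\quad \zeta=-e^{2z}.\tag{3.1}$$
Note that $z$ is a global coordinate on $\Lambda$.

The free outgoing Green function is $\frac i4\big(\frac{\lambda}{2\pi|x|}\big)^{\nu}H^{(1)}_\nu(\lambda|x|)$. Since $\nu$ is an integer, the series of the Hankel function shows that it equals $g_\zeta(x)-z\,b_\zeta(x)$, where
$$b_\zeta(x)=(2\pi)^{-d}\zeta^{\nu}\int_{\mathbb S^{d-1}}e^{i\lambda x\cdot\omega}d\omega .$$
Both $g_\zeta$ and $b_\zeta$ are entire in $\zeta$ and real for real $\zeta$. Accordingly, the single layer operator splits as
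$$V(\lambda)=T(\zeta)-zB(\zeta):\ H^{-1/2}(\Gamma)\to H^{1/2}(\Gamma).$$
Here $T$ and $B$ are entire, $B$ has a smooth kernel, and $T(\zeta)-T(0)$ is a pseudodifferential operator of order $-3$.

The operator $T_0=T(0)$ is the single layer operator of the Laplacian. It is positive definite and invertible if $d\ge4$. If $d=2$, its kernel is $-\frac1{2\pi}\log|x-y|$ plus a positive constant, and the same holds when $\operatorname{diam}\mathcal O<1$ (see [Mc]). A common dilation preserves isopolarity, so we assume this bound for both obstacles being compared.

Set $\|f\|_0^2=\langle T_0^{-1}f,f\rangle$. By Green's formula, $\mathcal E(f)=\|f\|_0^2$ for $d\ge4$, and $\mathcal E(f)=\min_{c\in\mathbb C}\|f+c\|_0^2$ for $d=2$. In both cases
$$M_n(Y)=\min_{\deg p<n}\|Y+p\|_0^2 .\tag{3.2}$$
We define $M_0$ by the same formula with $p=0$.

Treating $\zeta$ and $z$ as independent variables, we put
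$$K(\zeta)=T(\zeta)^{-1}B(\zeta),\qquad D(\zeta,z)=\det\big(I-zK(\zeta)\big).$$
These are meromorphic in $\zeta\in\mathbb C$ and holomorphic near $\zeta=0$. For $d=2$ the operator $T_0^{-1}(T(\zeta)-T_0)$ has order $-2$ on a curve, so it is of trace class. In this case we also have the entire function
$$\mathcal D(\zeta,z)=\det\big(T_0^{-1}(T(\zeta)-zB(\zeta))\big),\qquad D(\zeta,z)=\frac{\mathcal D(\zeta,z)}{\mathcal D(\zeta,0)}.$$

**Lemma 3.1.** *The operator $V(\lambda)$ is invertible for $0<\arg\lambda<\pi$. Let $\lambda_0\in\Lambda$, and suppose that $\lambda_0^2$ is not an interior Dirichlet eigenvalue. If $T(\lambda_0^2)$ is invertible, then the multiplicity of $\lambda_0$ as a resonance is the order of vanishing at $\lambda_0$ of $D$, restricted to $\Lambda$ by (3.1). For $d=2$ it is the order of vanishing of $\mathcal D$, with no assumption on $T$.*

This is standard, and we include a proof in the Appendix.

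The Taylor coefficients of $B(\zeta)$ have polynomial kernels, hence finite rank. So for each $N$ the operator $K(\zeta)$ is the sum of an operator of rank at most $r=r(N)$ and an operator of trace norm $O(|\zeta|^N)$. Its singular values therefore satisfy
$$\sum_{j>r}s_j(K(\zeta))\le C_N|\zeta|^N\qquad\text{for small }\zeta.\tag{3.3}$$

For $\lambda>0$ we have $B(\zeta)=WW^*$, where
$$W\varphi(x)=(2\pi)^{-d/2}\lambda^\nu\int_{\mathbb S^{d-1}}e^{i\lambda x\cdot\omega}\varphi(\omega)\,d\omega,\qquad x\in\Gamma .$$
For small $\lambda>0$ the operator $V(\lambda)$ is invertible, because $T(\zeta)$ is positive, $B(\zeta)\ge0$ and $\operatorname{Im}z\ne0$. Solving the exterior problem by a single layer potential gives the usual representation $S(\lambda)=I-i\pi W^*V(\lambda)^{-1}W$. Consequently, for such $\lambda$ and every $\mu\in\mathbb C$,
$$\det\big(I+\mu(S(\lambda)-I)\big)=\det\big(I-i\pi\mu V(\lambda)^{-1}B(\zeta)\big)=\frac{D(\zeta,z+i\pi\mu)}{D(\zeta,z)} .\tag{3.4}$$
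For integer $\mu$ this reflects the known relation between the scattering matrix and the sheets of $\Lambda$ (see [CH]).

## 4 Families of quasi-modes

### 4.1 The clusters

For small $\zeta>0$ the operator $K(\zeta)$ is self-adjoint and nonnegative for the scalar product defined by $T(\zeta)$. Denote its eigenvalues by $\kappa_1(\zeta)\ge\kappa_2(\zeta)\ge\cdots$. Set
$$J_n=\sum_{k\le n}\dim\mathcal H_k,\qquad J_{-1}=0,\qquad\gamma_n=\frac{2^{-n-\nu}}{(n+\nu)!}.$$

**Proposition 4.1.** *Let $m_j$, $J_{n-1}<j\le J_n$, be the eigenvalues of $M_n$ in decreasing order. Then $m_j>0$, and*
$$\kappa_j(\zeta)=\gamma_n^2\,\zeta^{\nu+n}\big(m_j+O(\sqrt\zeta)\big)\qquad\text{as }\zeta\to0^+ .$$

*Proof.* The $\kappa_j$ are the squares of the singular values of $W$, when $H^{1/2}(\Gamma)$ carries the norm $\langle T(\zeta)^{-1}f,f\rangle^{1/2}$. For $Y\in\mathcal H_k$ the Funk–Hecke formula gives
$$WY(x)=i^k|x|^{-\nu}J_{k+\nu}(\lambda|x|)\,Y(x/|x|)=i^k\gamma_k\lambda^{\nu+k}\big(Y(x)+O(\lambda^2)\big),$$
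where in this formula $J_{k+\nu}$ is the Bessel function.

Let $W_n$ be the restriction of $W$ to $\mathcal H_0\oplus\dots\oplus\mathcal H_n$. Then
$$A_n:=W_n^*T(\zeta)^{-1}W_n=L^*\big(G+O(\lambda^2)\big)L .$$
Here $L$ acts on $\mathcal H_k$ as multiplication by $i^k\gamma_k\lambda^{\nu+k}$, and $G$ is the matrix of the form $\|\cdot\|_0^2$. It is positive definite, since a harmonic polynomial vanishing on $\Gamma$ is zero.

If $\Pi$ is the orthogonal projection onto $\mathcal H_n$, we obtain
$$\gamma_n^2\zeta^{\nu+n}A_n^{-1}=\Pi G^{-1}\Pi+O(\lambda).$$
By (3.2), $M_n$ is the Schur complement in $G$ of the block of lower degrees. Hence $\Pi G^{-1}\Pi$ equals $M_n^{-1}$ on $\mathcal H_n$ and vanishes on the lower degrees. Thus the eigenvectors of $M_n$ are quasi-modes of the self-adjoint matrix on the left, with error $O(\lambda)$. By the min-max principle, the $\dim\mathcal H_n$ smallest eigenvalues of $A_n$ have the stated asymptotics.

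Finally, Taylor's formula for the exponential shows that $W=O(\lambda^{\nu+n+1})$ on the orthogonal complement of $\mathcal H_0\oplus\dots\oplus\mathcal H_n$. So the singular values of $W$ and $W_n$ differ by $O(\lambda^{\nu+n+1})$. ∎

### 4.2 Continuation to complex frequencies

**Proposition 4.2.** *Fix $n\ge1$ and put $N=\nu+n$. For every sufficiently large $\rho$ outside a discrete set, there are an integer $q\ge1$ and functions $k_1(t),\dots,k_{J_n}(t)$, holomorphic near $t=0$, such that for small $t\ne0$ and $\zeta=t^q$:*

1. *$|k_j(t)|>|\zeta|^N/\rho$;*
2. *in the region $|z|<\rho|\zeta|^{-N}$, the function $D(\zeta,z)$ is the product of $\prod_{j\le J_n}(1-zk_j(t))$ and a nowhere vanishing holomorphic function of $(t,z)$;*
3. *$k_j(t)=\kappa_j(t^q)$ for $t>0$.*

*Proof.* By (3.3),
$$|D(\zeta,\zeta^{-N}u)|\le\prod_j\big(1+|u||\zeta|^{-N}s_j(K(\zeta))\big)\le\big(1+C|u||\zeta|^{-N}\big)^re^{C|u|}.$$
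Hence, for a suitable integer $e$, the function $F(\zeta,u)=\zeta^eD(\zeta,\zeta^{-N}u)$ extends holomorphically to $\zeta=0$ with $F(0,\cdot)\not\equiv0$.

Choose $\rho$ so that $F(0,u)\ne0$ on $|u|=\rho$. By the Weierstrass preparation theorem, for small $\zeta$ and $|u|\le\rho$ the function $F$ is a monic polynomial in $u$ times a nonvanishing factor. The roots of this polynomial lie in $|u|<\rho$. By Puiseux's theorem they are holomorphic functions $u_j(t)$ of $t=\zeta^{1/q}$, for some $q$. None of them vanishes identically, since $D(\zeta,0)=1$.

The functions $k_j=\zeta^N/u_j$ are eigenvalues of $K(\zeta)$. They are therefore bounded, and so holomorphic at $t=0$. This gives items 1 and 2.

For small $t>0$ the $k_j(t)$ are exactly the eigenvalues exceeding $\zeta^N/\rho$. If $\rho$ is large, these are $\kappa_1,\dots,\kappa_{J_n}$ by Proposition 4.1. Two distinct $k_j$ do not meet for small $t>0$, so they can be numbered as in item 3. ∎

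By Proposition 4.1, all the $k_j$ vanish at $t=0$, except for $k_1$ when $d=2$.

## 5 From quasi-modes to isopolar invariants

Throughout this section $\mathcal O$ and $\mathcal O'$ are isopolar.

### 5.1 Trapping of the families

**Proposition 5.1.** *Let $j\ge1$ if $d\ge4$, and $j\ge2$ if $d=2$. Then $\kappa_j(\zeta)=\kappa_j'(\zeta)$ for all sufficiently small $\zeta>0$.*

*Proof.* Fix $n\ge1$ and apply Proposition 4.2 to both obstacles, with the same $\rho$ and a common $q$. Let $k$ be one of the functions $k_j$ or $k_j'$ with $k(0)=0$.

*Step 1. A string of resonances.* The function $t^{-q}e^{2/k(t)}$ has an essential singularity at $t=0$ and omits the value $0$. By Picard's theorem it equals $-1$ at a sequence of points $t_m\to0$. Put $z_m=1/k(t_m)$. Then $t_m^q=-e^{2z_m}$, so by (3.1) the number $z_m$ defines a point $\lambda_m\in\Lambda$ with $\lambda_m^2=t_m^q\to0$. For large $m$, Lemma 3.1 applies at $\lambda_m$ to both obstacles.

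*Step 2. Its multiplicities.* By item 1 of Proposition 4.2, the point $(t_m,z_m)$ lies in the region of item 2 for both obstacles. Thus only the finitely many families $k_j,k_j'$ with $j\le J_n$ can contribute to a resonance at $\lambda_m$. Any of them that is not identically equal to $k$ differs from $k$ at $t_m$ for large $m$.

Near $\lambda_m$ on $\Lambda$ we have $t=t_me^{2(z-z_m)/q}$, and
$$\frac{d}{dz}\Big(z-\frac1{k(t)}\Big)=1-\frac{2t}q\,\frac{d}{dt}\frac1{k(t)} .$$
The right side tends to infinity as $t\to0$, because $1/k$ has a pole. So $1-zk(t)$ has a simple zero at $\lambda_m$ for large $m$. The multiplicity of $\lambda_m$ is therefore $\#\{j\le J_n:k_j\equiv k\}$ for $\mathcal O$, and $\#\{j\le J_n:k_j'\equiv k\}$ for $\mathcal O'$.

*Step 3. Conclusion.* These two numbers are equal by isopolarity. Hence the two lists of functions vanishing at $t=0$ coincide, with repetitions. Ordering them for $t>0$ proves the claim for $j\le J_n$, and $n$ is arbitrary. ∎

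Together with Proposition 4.1, this proves item 1 of Theorem 1.

### 5.2 Equality of the determinants

**Proposition 5.2.** *We have $D\equiv D'$.*

*Proof.* Fix $z$ and $n$, and let $N=\nu+n$. By (3.3) and Proposition 4.1, $\sum_{j>J_n}\kappa_j(\zeta)=O(\zeta^N)$ as $\zeta\to0^+$. Therefore
$$D(\zeta,z)=\prod_{j\le J_n}\big(1-z\kappa_j(\zeta)\big)+O(\zeta^N),$$
and likewise for $D'$. If $d\ge4$, Proposition 5.1 gives $D-D'=O(\zeta^N)$ for every $N$. Both functions are holomorphic at $\zeta=0$, so they coincide.

Now let $d=2$. The operator $K(0)$ has rank one, and $\kappa_1(0)>0$. So $\kappa_1$ and $\kappa_1'$ are holomorphic near $\zeta=0$, and the same argument gives
$$(1-z\kappa_1')\,D=(1-z\kappa_1)\,D'.\tag{5.1}$$
It remains to show that $\kappa_1\equiv\kappa_1'$. Suppose that this is false.

*Step 1. Global continuation.* By (5.1),
$$D/D'=1+(\kappa_1'-\kappa_1)z+\kappa_1'(\kappa_1'-\kappa_1)z^2+\cdots.$$
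The coefficients of the left side are meromorphic in $\zeta\in\mathbb C$. Hence $\alpha=1/\kappa_1$ and $\alpha'=1/\kappa_1'$ extend to meromorphic functions on $\mathbb C$, which are real on the real axis. Then (5.1) becomes
$$(z-\alpha'(\zeta))\,\mathcal D(\zeta,z)=\phi(\zeta)\,(z-\alpha(\zeta))\,\mathcal D'(\zeta,z),\tag{5.2}$$
with a meromorphic function $\phi$.

*Step 2. Common zeros.* Let $\zeta_0\notin[0,\infty)$ be a point where $\alpha$ and $\alpha'$ are finite. By the first assertion of Lemma 3.1, neither $\mathcal D(\zeta_0,\cdot)$ nor $\mathcal D'(\zeta_0,\cdot)$ vanishes identically. So $\phi(\zeta_0)\neq0,\infty$ by (5.2).

At each point of $\Lambda$ above $\zeta_0$, the restrictions of $\mathcal D$ and $\mathcal D'$ vanish to the same order, by isopolarity. By (5.2), the same is true of $z-\alpha(\zeta)$ and $z-\alpha'(\zeta)$. Consider
$$f=e^{2\alpha}+\zeta,\qquad f'=e^{2\alpha'}+\zeta .$$
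By (3.1), the zeros of $f$ are the projections of the zeros of $z-\alpha(\zeta)$ on $\Lambda$, with the same orders, and similarly for $f'$. Neither $f$ nor $f'$ has zeros on $[0,\infty)$. Hence, away from the poles of $\alpha$ and $\alpha'$, the functions $f$ and $f'$ have the same zeros with multiplicities, and $\alpha=\alpha'$ at these zeros.

*Step 3. Contradiction.* If $\alpha$ or $\alpha'$ has a pole, then by Picard's theorem the common zeros accumulate at that pole. Thus $\alpha\equiv\alpha'$.

Otherwise $f$ and $f'$ are entire, and $f=e^hf'$ with $h$ entire. This reads
$$e^{2\alpha}+\zeta-e^{h+2\alpha'}-\zeta e^h=0 .$$
We use Borel's theorem [YY, Theorem 1.51]: if $\sum p_je^{g_j}\equiv0$, where the $p_j$ are polynomials and the $g_j$ are entire with nonconstant pairwise differences, then all $p_j$ vanish. Group together the terms whose exponents differ by constants. In the group with constant exponents, the term $\zeta$ can be cancelled only by $\zeta e^h$. Hence $e^h\equiv1$ and $e^{2\alpha}\equiv e^{2\alpha'}$. Since $\alpha$ and $\alpha'$ are real on the real axis, again $\alpha\equiv\alpha'$.

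In both cases we contradict $\kappa_1\not\equiv\kappa_1'$. ∎

### 5.3 End of the proof of Theorem 1

By (3.4) and Proposition 5.2,
$$\det\big(I+\mu(S(\lambda)-I)\big)=\det\big(I+\mu(S'(\lambda)-I)\big)$$
for all $\mu$ and small $\lambda>0$. By analyticity this holds for all $\lambda>0$. Comparing the zeros in $\mu$ gives item 2.

In particular, the scattering phases $\sigma(\lambda)=\frac1{2\pi i}\log\det S(\lambda)$ of the two obstacles differ by a constant. For every smooth obstacle one has the Weyl law $|\sigma(\lambda)|\sim c_d|\mathcal O|\lambda^d$ as $\lambda\to\infty$, with $c_d>0$ depending only on $d$ ([Ro], [C1]). Hence $|\mathcal O|=|\mathcal O'|$.

For a connected planar obstacle, Eckmann and Pillet [EP] proved the following. The number $\lambda_0^2$ is an interior Dirichlet eigenvalue of multiplicity $m$ if and only if exactly $m$ eigenvalues of $S(\lambda)$ tend to $1$ from the upper half-plane as $\lambda\uparrow\lambda_0$. Together with item 2, this completes item 3. ∎

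## 6 Determination of ellipsoids

Write $M_1(a\cdot x)=Ma\cdot a$ for $a\in\mathbb R^d$. The symmetric matrix $M$ is the polarization tensor of the conductor $\mathcal O$. By Theorem 1, its eigenvalues and $|\mathcal O|$ are isopolar invariants.

We use the Hashin–Shtrikman bound for $M$. Its case of equality is the subject of the Pólya–Szegő conjecture, solved by Kang and Milton [KM] and by Liu [Li]. Since our obstacles may be disconnected, we give the proof. Its last step is the classical argument of Dive [Di].

Let $w$ be the Newtonian potential with $\Delta w=1_{\mathcal O}$, so that
$$\nabla w(x)=\frac1{|\mathbb S^{d-1}|}\int_{\mathcal O}\frac{x-y}{|x-y|^d}\,dy .$$
Denote by $P$ the mean of the Hessian of $w$ over $\mathcal O$. Then $\operatorname{tr}P=1$.

**Lemma 6.1.** *We have $|\mathcal O|\operatorname{tr}M^{-1}\le1$. Equality holds if and only if $\nabla w-Px$ is equal to one constant vector on all of $\mathcal O$. In that case $P=|\mathcal O|M^{-1}$.*

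*Proof.* Let $c_a$ realize the minimum in (3.2) for $Y=a\cdot x$, and put $\psi_a=T_0^{-1}(a\cdot x+c_a)$. This is the unique density with zero integral for which $T_0\psi_a-a\cdot x$ is constant on $\Gamma$. For every real $\psi$ with zero integral,
$$Ma\cdot a-2\int_\Gamma\psi\;a\cdot x\,dS+\langle T_0\psi,\psi\rangle=\langle T_0(\psi-\psi_a),\psi-\psi_a\rangle\ge0 .\tag{6.1}$$

Take $\psi=b\cdot\mathbf n$, where $b\in\mathbb R^d$ and $\mathbf n$ is the outer unit normal. The divergence theorem gives
$$T_0\psi=b\cdot\nabla w,\qquad\int_\Gamma\psi\;a\cdot x\,dS=|\mathcal O|\,a\cdot b,\qquad\langle T_0\psi,\psi\rangle=|\mathcal O|\,Pb\cdot b .$$
In particular $P$ is positive definite. The choice $b=P^{-1}a$ in (6.1) yields $M\ge|\mathcal O|P^{-1}$, that is, $|\mathcal O|M^{-1}\le P$. Taking traces proves the inequality.

Equality of the traces means that $|\mathcal O|M^{-1}=P$. By (6.1), this holds exactly when $\psi_a=P^{-1}a\cdot\mathbf n$ for every $a$. This in turn says that $\nabla w-Px$ is constant on $\Gamma$. Its components are harmonic inside $\mathcal O$ and continuous up to $\Gamma$, so it is then constant on $\mathcal O$. ∎

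*Proof of Theorem 2.* Centre $E$ at the origin. It is classical that its potential $w_E$ is quadratic inside $E$, so $\nabla w_E=P_Ex$ there. Thus $E$ realizes equality in Lemma 6.1.

Let $\mathcal O$ be isopolar to $E$. By Theorem 1 it also realizes equality, and $P$ has the same eigenvalues as $P_E$. After a rotation and a translation of $\mathcal O$, we have $\nabla w=P_Ex$ on $\mathcal O$.

Let $\tau>0$ be the smallest number such that $\mathcal O\subset\tau E$, and choose $x_0\in\mathcal O\cap\partial(\tau E)$. By scaling, $\nabla w_{\tau E}=P_Ex$ on $\tau E$. Hence
$$0=\nabla w_{\tau E}(x_0)-\nabla w(x_0)=\frac1{|\mathbb S^{d-1}|}\int_{\tau E\setminus\mathcal O}\frac{x_0-y}{|x_0-y|^d}\,dy .$$
Take the scalar product with the outer normal of $\tau E$ at $x_0$. By convexity the integrand becomes positive in the interior of $\tau E$. So $\tau E\setminus\mathcal O$ has measure zero, and $\mathcal O=\tau E$ because $\mathcal O$ is closed. Equality of the volumes gives $\tau=1$. ∎

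## 7 Isopolar deformations of symmetric planar obstacles

Let $\mathcal O\subset\mathbb C$ be a connected obstacle, symmetric with respect to the real axis. The conformal map of $\{|\eta|>1\}$ onto its exterior has the form
$$\Phi(\eta)=a_0+r\Big(\eta+\sum_{k\ge1}a_k\eta^{-k}\Big),\qquad r>0,\quad a_k\in\mathbb R .$$

We express $M_n$ through the Grunsky coefficients. Such formulas are familiar for polarization tensors (see [CKL]). The Grunsky coefficients $b_{jk}=b_{kj}$ are defined by
$$-\sum_{j,k\ge1}b_{jk}\eta_1^{-j}\eta_2^{-k}=\log\frac{\Phi(\eta_1)-\Phi(\eta_2)}{r(\eta_1-\eta_2)}=\log\Big(1-\sum_{j,k\ge1}a_{j+k-1}\eta_1^{-j}\eta_2^{-k}\Big).$$
Expanding the logarithm gives
$$b_{jk}=a_{j+k-1}+\text{a polynomial in }a_1,\dots,a_{j+k-3}.\tag{7.1}$$
Let $C_n$ be the real symmetric matrix $(\sqrt{jk}\,b_{jk})_{1\le j,k\le n}$.

**Lemma 7.1.** *The matrices $I\pm C_n$ are positive definite. The two eigenvalues of $M_n$ are $2nr^{2n}p_n^\pm$, where $p_1^\pm=1\pm a_1$ and, for $n\geq2$,*
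$$p_n^\pm=1\pm nb_{nn}-v^T(I\pm C_{n-1})^{-1}v,\qquad v=\big(\sqrt{jn}\,b_{jn}\big)_{j<n}.\tag{7.2}$$

*Proof.* The Faber polynomial $F_k$ has degree $k$ and leading coefficient $r^{-k}$. It satisfies $F_k(\Phi(\eta))=\eta^k+k\sum_jb_{kj}\eta^{-j}$ (see [Po]). For $Q=\sum_{k=1}^nx_kF_k$ we therefore have
$$Q\circ\Phi=\sum_{k\le n}x_k\eta^k+\sum_{j\ge1}y_j\eta^{-j},\qquad y_j=\sum_kk\,b_{kj}x_k .$$

By the area formula, the Dirichlet integral of $\operatorname{Re}Q$ over $\mathcal O$ is $\pi\sum k|x_k|^2-\pi\sum j|y_j|^2$. Its bounded harmonic extension to the exterior is $\operatorname{Re}\sum(\bar x_j+y_j)\eta^{-j}$, where $x_j=0$ for $j>n$. This extension has Dirichlet integral $\pi\sum j|\bar x_j+y_j|^2$.

Write $\sqrt k\,x_k=\xi_k^++i\xi_k^-$ with real $\xi_k^\pm$. Adding the two integrals, we obtain
$$\mathcal E(\operatorname{Re}Q)=2\pi\sum_\pm(\xi^\pm)^T(I\pm C_n)\,\xi^\pm .$$
This proves positivity. Minimizing over $\xi_k^\pm$, $k<n$, gives $2\pi\sum_\pm p_n^\pm(\xi_n^\pm)^2$. The homogeneous part of degree $n$ of $\operatorname{Re}Q$ has squared norm $\pi r^{-2n}n^{-1}\sum_\pm(\xi_n^\pm)^2$ on $\mathbb S^1$. The formula for the eigenvalues follows. ∎

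*Proof of Theorem 3.* By item 1 of Theorem 1, the unordered pair $\{r^{2n}p_n^+,r^{2n}p_n^-\}$ is independent of $s$ for each $n$. By Carathéodory's kernel theorem, $r$ and the $a_k$ are continuous in $s$. We show by induction that each $a_k$, $k\ge1$, is trapped in a finite set, and is therefore constant.

For $n=1$ the pair is $\{r^2(1+a_1),r^2(1-a_1)\}$. So $r$ and $|a_1|$ are constant, and hence so is $a_1$.

Let $n\ge2$, and suppose that $a_1,\dots,a_{2n-3}$ are constant. By (7.1), the matrix $C_{n-1}$ is constant. So are all entries of $v$ except the last, which equals $\sqrt{n(n-1)}\,a_{2n-2}$ plus a constant. By (7.2),
$$p_n^++p_n^-=2-v^T\big[(I+C_{n-1})^{-1}+(I-C_{n-1})^{-1}\big]v .$$
The matrix in brackets is positive definite. Thus the right side is a polynomial of degree exactly two in $a_{2n-2}$, with coefficients independent of $s$. The left side is constant, so $a_{2n-2}$ takes at most two values and is constant.

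Now (7.1) and (7.2) show that $p_n^+$ equals $na_{2n-1}$ plus a constant. Since $p_n^+$ takes at most two values, $a_{2n-1}$ is constant too.

Hence only $a_0$ can depend on $s$, and the obstacles are translates of each other. ∎

## Appendix. Proof of Lemma 3.1

Let $\mathcal S(\lambda)$ be the single layer potential, and $\mathcal S^t(\lambda)$ its transpose. The family $V(\lambda)$ is holomorphic, Fredholm of index zero, and symmetric for the bilinear pairing $(\cdot,\cdot)$ on $\Gamma$.

Suppose that $0<\arg\lambda<\pi$ and $V(\lambda)\psi=0$. Then $\mathcal S(\lambda)\psi$ is an $H^1$ solution of the homogeneous Dirichlet problem on both sides of $\Gamma$, so it vanishes. The jump relation for its normal derivative gives $\psi=0$. Thus $V(\lambda)$ is invertible, and the direct sum of the interior and exterior resolvents is
$$R_0(\lambda)-\mathcal S(\lambda)V(\lambda)^{-1}\mathcal S^t(\lambda),\tag{A.1}$$
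where $R_0$ is the free resolvent. This identity continues to $\Lambda$. At $\lambda_0$ both $R_0$ and the interior resolvent are holomorphic.

Use $\zeta$ as a local coordinate at $\lambda_0$. Let $\mathcal P$ be the space of principal parts of the germs $V^{-1}f$, with $f$ holomorphic. By [GS], $\dim\mathcal P$ is the multiplicity of $\lambda_0$ as a characteristic value of $V$. It equals the order of vanishing of each determinant in the statement. It remains to identify $\dim\mathcal P$ with the rank of the residue of (A.1).

The map $j:\psi\mapsto\operatorname{Res}\mathcal S\psi$ is injective on $\mathcal P$. Indeed, if $j\psi=0$, then applying powers of $-\Delta-\lambda_0^2$ off $\Gamma$ shows that $\mathcal S\psi$ has no pole. By the jump relation, $\psi$ has none either.

The map $l$, sending $f\in L^2_{\rm comp}$ to the principal part of $V^{-1}\mathcal S^tf$, is onto $\mathcal P$. Indeed, the bilinear form $\operatorname{Res}(V\psi_1,\psi_2)$ is well defined and nondegenerate on $\mathcal P$. If $\psi$ is orthogonal to the range of $l$, then $\int f\,j\psi\,dx=0$ for all $f$, so $\psi=0$.

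The residue of (A.1) is $-j\circ l$, and its rank is therefore $\dim\mathcal P$. ∎

## References

[C1] T. Christiansen, Spectral asymptotics for compactly supported perturbations of the Laplacian on $\mathbb R^n$, Comm. Partial Differential Equations 23 (1998).

[C2] T. Christiansen, Resonances and balls in obstacle scattering with Neumann boundary conditions, Inverse Probl. Imaging 2 (2008).

[C3] T. Christiansen, Resonant rigidity for Schrödinger operators in even dimensions, Ann. Henri Poincaré 20 (2019).

[CH] T. Christiansen, P. Hislop, Some remarks on resonances in even-dimensional Euclidean scattering, Trans. Amer. Math. Soc. 368 (2016).

[CKL] D. Choi, J. Kim, M. Lim, Analytical shape recovery of a conductivity inclusion based on Faber polynomials, Math. Ann. 381 (2021).

[DH] K. Datchev, H. Hezari, Inverse problems in spectral geometry, arXiv:1108.5755.

[Di] P. Dive, Attraction des ellipsoïdes homogènes et réciproques d'un théorème de Newton, Bull. Soc. Math. France 59 (1931).

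[DKW] J. De Simoi, V. Kaloshin, Q. Wei, Dynamical spectral rigidity among $\mathbb Z_2$-symmetric strictly convex domains close to a circle, Ann. of Math. 186 (2017).

[EP] J.-P. Eckmann, C.-A. Pillet, Spectral duality for planar billiards, Comm. Math. Phys. 170 (1995).

[GS] I. Gohberg, E. Sigal, An operator generalization of the logarithmic residue theorem and the theorem of Rouché, Mat. Sb. 84 (1971).

[HaZe] A. Hassell, S. Zelditch, Determinants of Laplacians in exterior domains, Int. Math. Res. Not. (1999).

[HeZe] H. Hezari, S. Zelditch, One can hear the shape of ellipses of small eccentricity, Ann. of Math. 196 (2022).

[HZw] A. Hassell, M. Zworski, Resonant rigidity of $S^2$, J. Funct. Anal. 169 (1999).

[KM] H. Kang, G. W. Milton, Solutions to the Pólya–Szegő conjecture and the weak Eshelby conjecture, Arch. Ration. Mech. Anal. 188 (2008).

[Ko] I. Koval, Local strong Birkhoff conjecture and local spectral uniqueness of almost every ellipse, Invent. Math.

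[Li] L. Liu, Solutions to the Eshelby conjectures, Proc. R. Soc. A 464 (2008).

[Mc] W. McLean, *Strongly Elliptic Systems and Boundary Integral Equations*, Cambridge University Press, 2000.

[Po] Ch. Pommerenke, *Univalent Functions*, Vandenhoeck & Ruprecht, 1975.

[PT] G. Popov, P. Topalov, From KAM tori to isospectral invariants and spectral rigidity of billiard tables, arXiv preprint, 2016.

[Ro] D. Robert, On the Weyl formula for obstacles, in *Partial Differential Equations and Mathematical Physics*, Birkhäuser, 1996.

[YY] C.-C. Yang, H.-X. Yi, *Uniqueness Theory of Meromorphic Functions*, Kluwer, 2003.

[Z] S. Zelditch, Inverse resonance problem for $\mathbb Z_2$-symmetric analytic obstacles in the plane, IMA Vol. Math. Appl. 137, Springer, 2004.
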